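\documentclass{article}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\mysubsection}[1]{\medskip\noindent\textbf{#1.}\nopagebreak\par}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\tens}{\otimes}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\gr}{gr}
\let\phi\varphi
\let\epsilon\varepsilon
\let\subset\subseteq

\begin{document}

\title{Semistability and Shannon capacity\\ for tensor products of linear codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
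\maketitle

\begin{abstract}
The Harder-Narasimhan polygon of a linear code gives a lower bound on the information that the code loses on a noisy channel. We show that for codes built by many tensor products this bound is asymptotically exact, so that semistability decides whether they achieve capacity.

First take any flag of codes over a finite field, and form the codes of Reed-Muller type in its tensor powers. If the flag is semistable, they achieve capacity on symmetric channels. If it is not, they fail at every positive rate. Next, every tensor product of semistable codes of rates close to $1$ is close to capacity, whatever the lengths of the factors.

No symmetry of the codes is needed. The noise may vary from one position to another, and may act on vectors of any dimension. The proofs combine an induction over all subcodes with the entropic polynomial Freiman-Ruzsa theorem. Capacity is meant in the sense of vanishing equivocation and symbol error rate.
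\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Like a vector bundle on a curve or a euclidean lattice, a linear code has slopes and a canonical polygon. They were introduced by Randriambololona \cite{Ran}. A code $C$ is semistable when no subcode $C'$ has a larger ratio $\dim C'/w(C')$ than $C$, where $w$ is the size of the support. He proved that this property is preserved by tensor product. The analogue for lattices, conjectured by Bost, is now a theorem of Chen and Yuan \cite{CY}.

What semistability means for error correction has been less clear. One aim discussed in \cite{Ran} is a structure theory that recognizes good codes, and it is observed there that slopes seem too coarse for this. They do give an obstruction. Send a uniform codeword $X\in C$ through a memoryless symmetric channel of capacity $c$, and let $Y$ be the output. Then the equivocation satisfies
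\begin{equation}\label{intro}
H(X\mid Y)\;\geq\;\Lambda_C(c):=\max_{C'\subset C}\bigl(\dim C'-c\,w(C')\bigr),
\end{equation}
and $\Lambda_C$ is a Legendre transform of the canonical polygon. But there is no converse in general: a direct sum of copies of a short repetition code is semistable, and far from capacity. The purpose of this text is to prove a converse for tensor products.

\medskip

We begin with filtered codes. Let $\bA$ be a flag of codes in $\F_q^n$, with a real weight attached to each step. Its $m$-th tensor power is a flag of codes $C_m(\lambda)$ of length $N=n^m$. The repetition code in $\F_2^2$ gives the Reed-Muller codes in this way. For \emph{every} $\bA$ with at least two steps we show (Theorem~\ref{polygon}) that
\[
H(X\mid Y)=\Lambda_{C_m(\lambda)}(c)+o(N).
\]
This leads to a dichotomy. If $\bA$ is semistable, the codes $C_m(\lambda)$ achieve capacity. If it is not, their equivocation is linear in $N$ at every positive rate, however small the noise. So the question is settled by finitely many inequalities on $\bA$.

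For stable flags we get more (Theorem~\ref{stable}). At any fixed gap to capacity, every subcode has equivocation at most $e^{-\Omega(\sqrt m)}$ times its dimension. This holds for independent noise that need not be identically distributed. It also holds for symbols in $\F_q^d$, with the appropriate notion of capacity and with constants independent of $d$.

Then we turn to ordinary tensor products $A_1\tens\cdots\tens A_m$, the iterated codes of Elias \cite{Elias}. We show that they achieve capacity as soon as the $A_i$ are semistable with rates tending uniformly to $1$ (Theorem~\ref{products}). Nothing else is asked of the factors.

\medskip

Reed-Muller codes achieve capacity by the work of Kudekar et al.\ \cite{KKMPSU} for erasures, and of Reeves and Pfister \cite{RP} and Abbe and Sandon \cite{AS} for all binary symmetric channels, under bit and block error respectively. There are extensions to larger alphabets \cite{RP2}, to two users \cite{ASAU}, and to products of Reed-Muller codes \cite{PR,ASS}. These proofs use a large automorphism group. On the erasure channel, capacity is also known for Berman codes \cite{NK}, for powers of the parity-check code (see \cite{CLGLP}), and, under mild assumptions, for the product of two codes that already achieve it \cite{PSZ}.

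The work closest to ours is that of Abbe, Sandon, Shashkov and Viazovska \cite{ASSV}. The idea of applying the Freiman-Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT} to the Reed-Muller recursion is theirs. That theorem produces an unknown subspace, and they locate it by means of affine invariance.

Here no group is available. Instead we bound the equivocation of \emph{all} subspaces at once, as one does when bounding a maximal slope. The unknown subspace is then covered by the induction hypothesis. It follows that a subspace which does not split along the coordinates of the new factor satisfies the bound with room to spare, while one which splits is handled by semistability. The bound evolves as a martingale, as in Ar\i kan's polarization \cite{Arikan}, but we are free to prescribe this martingale provided that its steps are small.

Our results concern equivocation and the average symbol error. We do not prove that the block error vanishes, and we give no efficient decoder.

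\medskip

Throughout, $\F=\F_q$ has characteristic $p$, and $[n]=\{1,\dots,n\}$. All groups are finite $\F_p$-vector spaces. We set $\dim T=\log_q\#T$ and take entropies in base $q$. For $A\subset\F^n$ and $J\subset[n]$ we write $A_J=A\cap\F^J$. Semistable codes are assumed to have full support, so a code $A$ of rate $R$ is semistable when $\dim A_J\leq R\,\#J$ for all $J$.

\section{Harder-Narasimhan theory for additive noise}

\mysubsection{Basic definitions}

A \emph{noise} on a group $V$ is a pair $(Z,B)$, where $Z$ is a random element of $V$ and $B$ is side information with values in a standard Borel space. It defines the channel $x\mapsto(x+Z,B)$. Every binary-input symmetric channel has this form, as do the $q$-ary symmetric and erasure channels.

\begin{definition}
The \emph{equivocation} of a subgroup $T\subset V$ is
\[
\phi(T)=H(Z\mid Z\bmod T,\,B).
\]
\end{definition}

This equals $H(X\mid X+Z,B)$ for $X$ uniform on $T$. For $S\subset T$ the chain rule gives
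\begin{equation}\label{chain}
0\leq\phi(T)-\phi(S)=H(Z\bmod S\mid Z\bmod T,\,B)\leq\dim(T/S).
\end{equation}
By submodularity of entropy, $\phi$ is lower semimodular. Hence the subgroups of $V$ form a Harder-Narasimhan lattice in the sense of \cite{Ran}, with slopes in $[0,1]$. We denote the maximal slope of $T$ by
\[
\eta(T)=\max_{0\neq S\subset T}\frac{\phi(S)}{\dim S},\qquad\eta(0)=0.
\]

An \emph{alphabet} is a finite-dimensional $\F$-vector space $E$. The \emph{linear capacity} of a noise on $E$ is $c=1-\eta(E)$. A code $C\subset\F^N$ is used over $E$ as $C\tens E\subset E^N$.

When the lattice is semistable, $c=1-H(Z\mid B)/\dim E$ is the Shannon capacity per $\F$-symbol. By a \emph{symmetric channel} we mean a semistable noise on $E=\F$, applied independently at each position. For $q$ prime, every noise on $\F$ is semistable. For any $q$, so is a noise whose law is invariant under $\F^\times$, since the canonical filtration is unique.

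For a symmetric channel and a subcode $C'\subset C$ with support $J$, we get from \eqref{chain}
\[
\phi(C)\geq\phi(C')\geq\phi(\F^J)-(\#J-\dim C')=\dim C'-c\,\#J.
\]
This is \eqref{intro}. The same computation shows that the linear capacity is the right threshold for an unstable noise. Indeed, let $C$ be defined over $\F_p$, of rate $R$, and let $T\subset E$ have maximal slope. Then the words of $C\tens E$ with entries in $T$ already have equivocation at least $N(R-c)\dim T$.

\mysubsection{Heights}

Let $V$ carry an increasing filtration $(V^{\leq s})_{s\in\R}$, right continuous and going from $0$ to $V$. For a subgroup $T$ set
\[
m_s(T)=\dim\frac{T\cap V^{\leq s}}{T\cap V^{<s}},\qquad\hgt(T)=\sum_s s\,m_s(T).
\]
We call $\hgt(T)$ the \emph{height} of $T$, and the $s$ with $m_s(V)>0$ the \emph{jumps}. For $S\subset T$ we have $m_s(T/S):=m_s(T)-m_s(S)\geq0$. For large $M$,
\begin{equation}\label{integral}
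\hgt(T)=M\dim T-\int_{-\infty}^M\dim(T\cap V^{\leq s})\,ds.
\end{equation}
In particular $\hgt$ is upper semimodular.

\begin{definition}
A noise on a filtered group is \emph{dominated} if $\phi(T)\leq\hgt(T)$ for every subgroup $T$.
\end{definition}

For a filtration with a single jump $s$, this says $\eta(V)\leq s$.

\mysubsection{Direct sums}

Consider independent noises $(Z_j,B_j)$ on $V_j$, for $j=1,2$, and a subgroup $K\subset V_1\oplus V_2$. Let $T_j$ be the projection of $K$ to $V_j$, and let $S_j=K\cap V_j$. By Goursat's lemma, $K$ identifies $T_1/S_1$ and $T_2/S_2$ with one group $G$. Extend the maps $T_j\to G$ to homomorphisms $\rho_j:V_j\to G$. Then $K$ is the kernel of
\[
(z_1,z_2)\mapsto(z_1\bmod T_1,\ z_2\bmod T_2,\ \rho_1z_1-\rho_2z_2).
\]
Put $\xi_j=\rho_jZ_j$ and $B_j'=(Z_j\bmod T_j,B_j)$. These are two independent noises on $G$, and \eqref{chain} gives
\begin{equation}\label{goursat}
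\begin{aligned}
H(\xi_j\mid B'_j)&=\phi(T_j)-\phi(S_j),\\
H(\xi_1-\xi_2\mid B_1',B_2')&=\phi(T_1)+\phi(T_2)-\phi(K).
\end{aligned}
\end{equation}

More generally let $V=\bigoplus_xV_x$, with a totally ordered index set. For $K\subset V$, let $\lead_xK$ be the projection to $V_x$ of $K\cap\bigoplus_{y\leq x}V_y$. Note that $\dim K=\sum_x\dim\lead_xK$.

\begin{lemma}\label{devissage}
\begin{enumerate}[(i)]
\item For independent noises on the $V_x$, we have $\phi(K)\leq\sum_x\phi(\lead_xK)$.
\item For a direct sum of filtrations, we have $\hgt(K)\geq\sum_x\hgt(\lead_xK)$.
\end{enumerate}
Consequently a direct sum of independent dominated noises is dominated.
\end{lemma}
\begin{proof}
By induction it suffices to treat two summands, where the leading groups are $S_1$ and $T_2$. Assertion (i) follows from \eqref{goursat} and $H(\xi_1-\xi_2\mid B_1',B_2')\geq H(\xi_1\mid B_1')$. Assertion (ii) follows from \eqref{integral} and
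\[
\dim(K\cap V^{\leq s})\leq\dim(S_1\cap V_1^{\leq s})+\dim(T_2\cap V_2^{\leq s}).\qedhere
\]
\end{proof}

\section{Subgroups that do not split}

The Ruzsa distance between two independent noises on a group $G$ is
\[
d=H(\xi_1-\xi_2\mid B_1,B_2)-\tfrac12H(\xi_1\mid B_1)-\tfrac12H(\xi_2\mid B_2)\geq0.
\]
Without side information it is written $d[\xi_1;\xi_2]$, and it satisfies the triangle inequality. We need one deep result.

\begin{theorem}[{\cite[Th.~1.3]{GGMT}}]\label{PFR}
There is a constant $C_p$, depending only on $p$, with the following property. For any random elements $\xi_1,\xi_2$ of a finite $\F_p$-vector space, there is a subgroup $U$ such that a uniform element $\upsilon$ of $U$ satisfies $d[\xi_j;\upsilon]\leq C_p\,d[\xi_1;\xi_2]$ for $j=1,2$.
\end{theorem}

From now on we set $\kappa=2(C_p+1)$. We use Theorem~\ref{PFR} with side information, as is also done in \cite{ASSV}.

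\begin{lemma}\label{condPFR}
For two independent noises on $G$ at distance $d$, there is a subgroup $U$ with
\[
H(\xi_1\bmod U\mid B_1)+\bigl(\dim U-H(\xi_1\mid\xi_1\bmod U,\,B_1)\bigr)\leq\kappa d.
\]
\end{lemma}
\begin{proof}
Write $\xi_j^{b}$ for $\xi_j$ conditioned on $B_j=b$, so that $d$ is the average of $d[\xi_1^{b_1};\xi_2^{b_2}]$. Fix $b_2$ for which the average over $b_1$ is at most $d$. Some $b_1$ then has $d[\xi_1^{b_1};\xi_2^{b_2}]\leq d$, so Theorem~\ref{PFR} gives $U$ with $d[\xi_2^{b_2};\upsilon]\leq C_pd$. By the triangle inequality, the average of $d[\xi_1^{b_1};\upsilon]$ is at most $(C_p+1)d$. To conclude, note that $H(\xi-\upsilon)=H(\xi\bmod U)+\dim U$, whence
\[
2d[\xi;\upsilon]=H(\xi\bmod U)+\dim U-H(\xi\mid\xi\bmod U).\qedhere
\]
\end{proof}

The next statement is the key to our induction. It improves the last assertion of Lemma~\ref{devissage} by an amount that measures how far $K$ is from a direct sum.

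\begin{proposition}\label{gain}
Let $V_1,V_2$ be filtered with jumps in $[0,1]$, and carry independent dominated noises. Let $K\subset V_1\oplus V_2$, with $S_1\subset T_1\subset V_1$ as above. Then
\[
\hgt(K)-\phi(K)\geq\frac1\kappa\sum_s\min(s,1-s)\,m_s(T_1/S_1).
\]
\end{proposition}
\begin{proof}
Write $\delta=\hgt-\phi\geq0$, and let $d$ be the distance between the noises $(\xi_j,B'_j)$ of \eqref{goursat}. Then
\[
\phi(K)=\tfrac12\bigl(\phi(T_1)+\phi(S_1)+\phi(T_2)+\phi(S_2)\bigr)-d.
\]
Applying Lemma~\ref{devissage}(ii) for both orders of the summands, we also get
\[
\hgt(K)\geq\tfrac12\bigl(\hgt(T_1)+\hgt(S_1)+\hgt(T_2)+\hgt(S_2)\bigr).
\]
Hence
\begin{equation}\label{slack}
\delta(K)\geq d+\tfrac12\bigl(\delta(T_1)+\delta(S_1)\bigr).
\end{equation}

Take the subgroup of $G$ given by Lemma~\ref{condPFR}, and let $U$ be its preimage in $T_1$. So $S_1\subset U\subset T_1$, and by \eqref{chain} the Lemma reads
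\[
\bigl(\phi(T_1)-\phi(U)\bigr)+\bigl(\dim(U/S_1)-\phi(U)+\phi(S_1)\bigr)\leq\kappa d.
\]
Although $U$ is unknown, domination gives $\phi(U)\leq\hgt(U)$. Using this in both brackets, we find
\[
\sum_s s\,m_s(T_1/U)+\sum_s(1-s)\,m_s(U/S_1)\leq\kappa d+\delta(T_1)+\delta(S_1).
\]
The left side is at least $\sum_s\min(s,1-s)\,m_s(T_1/S_1)$. The right side is at most $\kappa\,\delta(K)$, by \eqref{slack} and $\kappa\geq2$.
\end{proof}

\section{Filtered codes}

\mysubsection{Semistability}

A \emph{filtered code} $\bA$ of length $n$ is a filtration of $\F^n$ by linear codes $\bA^{\leq s}$. Its \emph{mean} is $\mu=\hgt(\F^n)/n$.

\begin{definition}
We say $\bA$ is \emph{semistable} if $\hgt(\F^J)\geq\mu\,\#J$ for all $J\subset[n]$. We say it is \emph{stable} if the inequality is strict for $J\neq\emptyset,[n]$.
\end{definition}

This is the condition of Faltings and W\"ustholz \cite{FW} for filtered spaces, tested on coordinate subspaces. By \eqref{integral}, for nonempty $J$,
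\[
\frac{\hgt(\F^J)}{\#J}-\mu=\int_\R\Bigl(\frac{\dim\bA^{\leq s}}{n}-\frac{\dim(\bA^{\leq s})_J}{\#J}\Bigr)ds.
\]
So $\bA$ is semistable if its nonzero members are. For a two-step filtration $0\subsetneq A\subsetneq\F^n$ we recover exactly the semistability of the code $A$.

A basis of $\F^n$ is \emph{adapted} if each $\bA^{\leq s}$ is spanned by a part of it. The \emph{weight} of a basis vector is the least $s$ for which it lies in $\bA^{\leq s}$. The tensor product $\bA_1\tens\cdots\tens\bA_m$ is defined by multiplying adapted bases and adding weights. Let $W_i$ be the weight of a uniform basis vector of $\bA_i$, chosen independently for each $i$. Then the code
\[
C(\lambda)=(\bA_1\tens\cdots\tens\bA_m)^{\leq\lambda}
\]
has rate
\begin{equation}\label{rate}
R(\lambda)=\Pr(W_1+\cdots+W_m\leq\lambda).
\end{equation}

\begin{example}
Give weight $0$ to a code $A$ and weight $1$ to a complement. In the $m$-th power, $C(0)=A^{\tens m}$, and $C(\lambda)$ is spanned by the pure tensors with at most $\lambda$ factors outside $A$. The binary $[2,1,2]$-code yields the Reed-Muller codes. Longer parity-check and repetition codes yield the Berman codes and their duals. The flag of Reed-Solomon codes on $S\subset\F$, weighted by degree, yields the polynomials of degree at most $\lambda$ on $S^m$. All these filtered codes are stable. But $A$ may equally be a stable code with no permutation automorphism.
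\end{example}

When $q$ is not prime we need to test additive subgroups as well.

\begin{lemma}\label{additive}
Let $\bA$ be semistable of mean $\mu$, and let $S=S_1\oplus\cdots\oplus S_n$ with subgroups $S_j\subset\F$. Then $\hgt(S)\geq\mu\dim S$.
\end{lemma}
\begin{proof}
The function $\hgt-\mu\dim$ is upper semimodular on the lattice of such $S$, so it has a largest minimizer. It is also invariant under $\F^\times$. Hence this minimizer is an $\F$-subspace, that is, some $\F^J$.
\end{proof}

\mysubsection{Adding one factor}

Let $V=\bigoplus_x\F v_x$ be filtered by giving weight $g_x\in[0,1]$ to $v_x$. In the direct sum filtration of $V^n=\bigoplus_x\F^n\tens v_x$, the whole summand $\F^n\tens v_x$ has weight $g_x$. We show that this weight can be spread out in any semistable way, provided that it is not spread too far.

\begin{proposition}\label{step}
For each $x$ let $\bA_x$ be a semistable filtered code of length $n$ and mean $g_x$, whose jumps are within
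\[
\epsilon_x=\frac{\min(g_x,1-g_x)}{\kappa n}
\]
of $g_x$. Then the direct sum of $n$ independent dominated noises on $V$ is dominated for the filtration $\bigoplus_x\bA_x\tens v_x$ of $V^n$.
\end{proposition}
\begin{proof}
Write $\hgt$ for the direct sum filtration of $V^n$, and $\hgt'$ for the new one. Let $K\subset V^n$. Let $T_j$ be its projection to the $j$-th copy of $V$, and $S_j$ its intersection with that copy. Order the indices $x$ so that $g_x$ is nondecreasing, and put
\[
K_x=\lead_xK\subset\F^n,\qquad S_{j,x}=\lead_xS_j\subset\F,\qquad T_{j,x}=\lead_xT_j\subset\F.
\]
Then
\begin{equation}\label{sandwich}
\bigoplus_jS_{j,x}\subset K_x\subset\bigoplus_jT_{j,x}.
\end{equation}
Set $\nu_{j,x}=\dim(T_{j,x}/S_{j,x})$. By the choice of the order,
\[
\hgt(K)=\sum_xg_x\dim K_x,\qquad m_s(T_j/S_j)=\sum_{x:\,g_x=s}\nu_{j,x}.
\]

Apply Proposition~\ref{gain} to the $j$-th copy of $V$ and the sum of the others, which is dominated by Lemma~\ref{devissage}. Averaging over $j$ gives
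\begin{equation}\label{saving}
\phi(K)\leq\hgt(K)-\sum_x\epsilon_x\sum_j\nu_{j,x}.
\end{equation}

On the other hand, Lemma~\ref{additive} applies to the left side of \eqref{sandwich}, whose codimension in $K_x$ is at most $\sum_j\nu_{j,x}$. All jumps of $\bA_x$ are at least $g_x-\epsilon_x$. So the height of $K_x$ in $\bA_x$ is at least
\[
g_x\dim K_x-\epsilon_x\sum_j\nu_{j,x}.
\]
Sum over $x$ and use Lemma~\ref{devissage}(ii). This shows that $\hgt'(K)$ is at least the right side of \eqref{saving}.
\end{proof}

\mysubsection{Stable factors}

\begin{theorem}\label{stable}
For every finite set of stable filtered codes over $\F$, there is a constant $a>0$ with the following property. Let $\bA_1,\dots,\bA_m$ belong to this set, and let $E$ be any alphabet. Put independent noises on the positions of $\bA_1\tens\cdots\tens\bA_m$, each of linear capacity at least $c\in(0,1)$. Then
\[
\eta\bigl(C(\lambda)\tens E\bigr)\leq\frac{e^{-at}}{c-R(\lambda+t)}
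\]
for all $\lambda\in\R$ and $t\geq0$ such that $R(\lambda+t)<c$.
\end{theorem}

A stable filtered code of length at least $2$ has weights of positive variance. For such factors, if $R(\lambda)\leq c-\epsilon$, the central limit theorem allows $t$ of order $\epsilon\sqrt m$. The bound is then $e^{-\Omega(\sqrt m)}$.

\begin{proof}
After shifting the weights we may assume that all means are $0$. Let $n$ bound the lengths and $M$ the absolute values of the weights. By stability there is $\theta>0$ such that $\hgt(\F^J)\geq\theta$ for every proper nonempty set $J$ of coordinates of every factor. Choose $a>0$ with
\begin{equation}\label{choicea}
2nM(e^{aM}-1)\leq\theta,\qquad e^{2aM}-1\leq\frac1{\kappa n}.
\end{equation}

Let $\sigma(z)=1/(1+e^{-z})$. For $0\leq i\leq m$ define the increasing function
\[
G_i(y)=\EE\,\sigma\bigl(a(y+W_{i+1}+\cdots+W_m-\lambda_0)\bigr),
\]
where $\lambda_0$ is chosen so that $G_0(0)=1-c$. Then $G_{i-1}(y)=\EE\,G_i(y+W_i)$. The logarithms of $\sigma$, $1-\sigma$ and $\sigma'$ are $1$-Lipschitz. Such bounds pass to averages, so the logarithms of $G_i$, $1-G_i$ and $G_i'$ are $a$-Lipschitz.

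Let $V_i$ be the tensor product of $E$ and the ambient spaces of the first $i$ factors, with the product basis. Filter $V_i$ by giving weight $G_i(y)$ to each basis vector whose weights in $\bA_1,\dots,\bA_i$ add up to $y$.

\emph{Claim: any family of independent noises of linear capacity at least $c$ on the positions of $V_i$ is dominated.}

For $i=0$ this says $\eta(E)\leq1-c$. To pass from $i-1$ to $i$ we use Proposition~\ref{step}. Let $v_x$ be a basis vector of $V_{i-1}$, of weight $g_x=G_{i-1}(y)$. The corresponding $\bA_x$ is the flag of $\bA_i$, with each jump $w$ replaced by $G_i(y+w)$. Its mean is $g_x$.

For $|w|\leq M$ we have
\[
G_i(y+w)=G_i(y)+G_i'(y)\bigl(w+r(w)\bigr),\qquad|r(w)|\leq M(e^{aM}-1).
\]
So for $J$ proper and nonempty, the height of $\F^J$ in $\bA_x$ exceeds $g_x\#J$ by at least
\[
G_i'(y)\bigl(\theta-2nM(e^{aM}-1)\bigr)\geq0.
\]
Thus $\bA_x$ is semistable. Any two of its jumps $s,s'$ satisfy $s\leq e^{2aM}s'$ and $1-s\leq e^{2aM}(1-s')$. Hence they all lie within $(e^{2aM}-1)\min(g_x,1-g_x)$ of $g_x$. By \eqref{choicea}, Proposition~\ref{step} applies, and the Claim follows.

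For $i=m$, the space $C(\lambda)\tens E$ is spanned by basis vectors of weight at most $G_m(\lambda)$. Therefore
\[
\eta\bigl(C(\lambda)\tens E\bigr)\leq\sigma\bigl(a(\lambda-\lambda_0)\bigr)\leq e^{a(\lambda-\lambda_0)}.
\]
It remains to locate $\lambda_0$. Put $z=a(\lambda+t-\lambda_0)$. By \eqref{rate},
\[
1-c=G_0(0)\geq\sigma(z)\bigl(1-R(\lambda+t)\bigr).
\]
So $e^z=\sigma(z)/(1-\sigma(z))\leq(1-c)/(c-R(\lambda+t))$, and we conclude.
\end{proof}

\begin{remark}
Take $E=\F_2^d$. Then $C\tens E$ describes $d$ users who all employ the code $C$ and suffer correlated noise. Theorem~\ref{stable} says in particular that Reed-Muller codes reach the best rate possible for a common linear code, at a speed that does not depend on $d$.
\end{remark}

\section{Equivocation and the canonical polygon}

We now drop the stability assumption. Let $\bA$ be any filtered code of length $n$ with at least two jumps. Put $N=n^m$ and $C_m(\lambda)=(\bA^{\tens m})^{\leq\lambda}$, and let $R_m(\lambda)$ be the rate of this code.

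\begin{theorem}\label{polygon}
Fix $c\in(0,1)$. As $m\to\infty$, uniformly in $\lambda$ and in the symmetric channel of capacity $c$, we have
\[
\phi\bigl(C_m(\lambda)\bigr)=\Lambda_{C_m(\lambda)}(c)+o(N).
\]
Moreover:
\begin{enumerate}[(i)]
\item If $\bA$ is semistable, then $\phi(C_m(\lambda))=N\,(R_m(\lambda)-c)_++o(N)$.
\item If $\bA$ is not semistable and $\liminf R_m(\lambda_m)>0$, then $\liminf\phi(C_m(\lambda_m))/N>0$.
\end{enumerate}
Thus these codes achieve capacity if and only if $\bA$ is semistable.
\end{theorem}

We first cut $\bA$ into stable pieces. Define $\emptyset=J_0\subsetneq J_1\subsetneq\cdots\subsetneq J_r=[n]$ by taking for $J_\alpha$ a smallest set $J\supsetneq J_{\alpha-1}$ that minimizes
\[
\frac{\hgt(\F^J)-\hgt(\F^{J_{\alpha-1}})}{\#J-\#J_{\alpha-1}}.
\]
Call this minimum $\mu_\alpha$, so that $\mu_1\leq\cdots\leq\mu_r$. Let $P_\alpha=J_\alpha\setminus J_{\alpha-1}$. Let $\gr^\alpha$ be the filtered code formed by the projections to $P_\alpha$ of the $(\bA^{\leq s})_{J_\alpha}$. For $I\subset P_\alpha$, the height of $\F^I$ in $\gr^\alpha$ is $\hgt(\F^{J_{\alpha-1}\cup I})-\hgt(\F^{J_{\alpha-1}})$. Hence $\gr^\alpha$ is stable of mean $\mu_\alpha$.

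Any two flags have a common adapted basis. Choose one for $\bA$ and the $\F^{J_\alpha}$. A basis vector has \emph{type} $\alpha$ if it lies in $\F^{J_\alpha}$ but not in $\F^{J_{\alpha-1}}$. Those of type $\alpha$ project to an adapted basis of $\gr^\alpha$.

Normalize the mean of $\bA$ to be $0$. Let $\alpha$ and $W$ be the type and weight of a uniform basis vector, and set
\[
\sigma_1^2=\EE\,\mu_\alpha^2,\qquad\sigma_2^2=\EE\,(W-\mu_\alpha)^2.
\]
Then $\bA$ is semistable if and only if $\sigma_1=0$.

\begin{proof}[Proof of Theorem~\ref{polygon}]
Write $C=C_m(\lambda)$. To a word $u\in[r]^m$ we attach the block $P_u=\prod_iP_{u_i}$ of size $N_u$, the number $\mu_u=\sum_i\mu_{u_i}$, and the code
\[
C_u(\lambda)=(\gr^{u_1}\tens\cdots\tens\gr^{u_m})^{\leq\lambda}\subset\F^{P_u},
\]
of rate $R_u(\lambda)$. We give $u$ the probability $N_u/N$, so that its letters are independent. We will show
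\begin{equation}\label{formula}
\frac{\phi(C)}N-o(1)\;\leq\;\EE\,(R_u(\lambda)-c)_+\;\leq\;\frac{\Lambda_C(c)}N+o(1).
\end{equation}
With \eqref{intro}, this makes the three quantities equal up to $o(1)$.

Suppose first that $\sigma_2>0$. By the law of large numbers, with probability $1-o(1)$ the variances of the weights of the $\gr^{u_i}$ add up to $(1+o(1))\sigma_2^2m$. Call such a word typical. For typical $u$ the Berry-Esseen theorem gives, uniformly in $\lambda'$,
\begin{equation}\label{BE}
R_u(\lambda')=\Phi\Bigl(\frac{\lambda'-\mu_u}{\sigma_2\sqrt m}\Bigr)+o(1),
\end{equation}
where $\Phi$ is the normal distribution function.

A product basis vector of type $u$ is supported on the blocks $P_{u'}$ with $u'\leq u$ letter by letter. So for the lexicographic order we have $\lead_uC=C_u(\lambda)$, and Lemma~\ref{devissage} gives
\[
\phi(C)\leq\sum_u\phi(C_u(\lambda)).
\]
Fix $0<\epsilon<c$ and a typical $u$. By \eqref{BE} there is $\lambda'\leq\lambda$ with $R_u(\lambda')=\min(R_u(\lambda),c-\epsilon)+o(1)$. For large $m$ we also have $R_u(\lambda'+m^{1/4})\leq c-\epsilon/2$. Theorem~\ref{stable}, applied to the set of the $\gr^\alpha$, gives $\phi(C_u(\lambda'))=o(N_u)$. Then by \eqref{chain},
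\[
\phi(C_u(\lambda))\leq N_u\bigl((R_u(\lambda)-c)_++\epsilon+o(1)\bigr).
\]
The other words contribute $o(N)$. As $\epsilon$ is arbitrary, this proves the left half of \eqref{formula}.

For the right half, let $D$ be the set of words with
\[
\mu_u\leq\lambda-\sigma_2\sqrt m\,\Phi^{-1}(c).
\]
Since the $\mu_\alpha$ are nondecreasing, $D$ is closed under lowering letters. Hence the basis vectors of $C$ with type in $D$ span a subcode supported on $\bigcup_{u\in D}P_u$, and
\[
\Lambda_C(c)\geq\sum_{u\in D}N_u\,(R_u(\lambda)-c).
\]
By \eqref{BE}, a typical word has $R_u(\lambda)\geq c-o(1)$ if it lies in $D$, and $R_u(\lambda)\leq c+o(1)$ otherwise. This proves the right half.

If $\sigma_2=0$, then $C_u(\lambda)$ is the whole space for $u\in D$ and zero otherwise. The same two bounds then give \eqref{formula} with no error term.

In case (i) all $\mu_u$ vanish, and $\sigma_2>0$ since $\bA$ has two jumps. So \eqref{BE} gives $R_u(\lambda)=R_m(\lambda)+o(1)$ for typical $u$, and we conclude by \eqref{formula}.

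In case (ii), \eqref{rate} and Chebyshev's inequality give $\lambda_m\geq-b\sqrt m$ for some constant $b$ and all large $m$. Since $\sigma_1>0$, for any constant $b'$ the event $\mu_u\leq-(b+b')\sqrt m$ has probability bounded below, by the central limit theorem. If $b'$ is large, then $R_u(\lambda_m)\geq(1+c)/2$ on this event, outside a set of probability $o(1)$. So the middle term of \eqref{formula} is bounded below.
\end{proof}

\section{Tensor products of semistable codes}

We come back to the tensor product of unfiltered codes. Here the lengths of the factors are not bounded, and no two factors need be alike.

\begin{theorem}\label{products}
For every $\epsilon\in(0,\frac12)$ there is $r>0$, depending only on $\epsilon$ and $p$, with the following property. Let $A_1,\dots,A_m$ be semistable codes of rates at least $1-r$, and let $C=A_1\tens\cdots\tens A_m$ have rate $R$. Then for any alphabet $E$ and any independent noises of linear capacity at least $R+\epsilon$,
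\[
\eta(C\tens E)\leq\epsilon.
\]
\end{theorem}

Nonzero codes with a transitive automorphism group are semistable, so this covers products of long parity-check or Hamming codes. For instance, the $m$-th power of the $[m,m-1]$ parity-check code has rate tending to $1/e$, and it achieves capacity on every symmetric channel.

This time each factor must lower the maximal slope by asymptotically the optimal amount, so we cannot afford to lose the constant $\kappa$. We will spread it over many rows. In the rest of this section, the entropy of a variable built from several noises is always conditional on their side information.

\begin{lemma}\label{asym}
Let $x,y$ be independent noises on a group $T$ of dimension $t$. Suppose that $x$ has maximal slope at most $h\in(0,1)$, and set
\[
\Gamma=\bigl(ht-H(x)\bigr)+\bigl(H(x+y)-H(y)\bigr).
\]
Then for every integer $L\geq1$,
\[
t-H(y)\leq\frac{\kappa t}{Lh}+\Bigl(2^L+\frac1h\Bigr)\Gamma.
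\]
\end{lemma}
\begin{proof}
Both brackets in $\Gamma$ are nonnegative. Let $s_k$ be a sum of $k$ independent copies of $x$. The Kaimanovich-Vershik inequality \cite{KV} states that $H(y+s_k)-H(y)\leq k\,(H(y+x)-H(y))$. Hence
\begin{equation}\label{KVineq}
H(s_k)\leq H(y)+k\Gamma.
\end{equation}

All the $H(s_k)$ lie in $[0,t]$. So some $k=2^i$ with $0\leq i<L$ has $H(s_{2k})-H(s_k)\leq t/L$. This difference is the distance between $s_k$ and an independent copy of $-s_k$. Lemma~\ref{condPFR} gives a subgroup $U$ such that the nonnegative numbers
\[
\alpha=H(s_k\bmod U),\qquad\beta=\dim U-H(s_k\mid s_k\bmod U)
\]
have sum at most $\kappa t/L$. The slope bound at $U$ gives
\[
\alpha\geq H(x\bmod U)\geq H(x)-h\dim U\geq h(t-\dim U)-\Gamma.
\]
Therefore
\[
t-H(s_k)\leq t-\dim U+\beta\leq\frac{\alpha+\beta+\Gamma}h,
\]
and we conclude by \eqref{KVineq}.
\end{proof}

\begin{proposition}\label{onefactor}
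Let $A\subset\F^n$ be semistable of rate $R<1$, and put $J=\lceil1/(1-R)\rceil$. Consider $n$ independent noises on an alphabet $V$, each of maximal slope at most $h\in(0,1)$. Then for every integer $L\geq1$,
\[
\eta(A\tens V)\leq h-\frac{1-h-\kappa/(Lh)}{J+2^L+1/h}.
\]
\end{proposition}
\begin{proof}
In a parity-check matrix of $A$, the columns indexed by $S\subset[n]$ have rank $\#S-\dim A_S$. By semistability this is at least $\#S/J$. So Edmonds' covering theorem \cite{Edmonds} partitions $[n]$ into $J$ sets $P_j$ of independent columns, some possibly empty. Put $V_j=V^{P_j}$, and let $X_j$ be the noise on $V_j$. By Lemma~\ref{devissage}, the noises on $V_j$ and on $V^n$ have maximal slope at most $h$.

Let $K\subset A\tens V$ be a subgroup, and put $\Gamma=h\dim K-\phi(K)$. Since $K\cap V_j=0$, we may view each $V_j$ inside $\Omega=V^n/K$. There we set
\[
\Omega_j=V_1+\cdots+V_j,\qquad T_j=V_j\cap\Omega_{j-1},\qquad Y_j=X_1+\cdots+X_j,
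\]
with $\Omega_0=0$ and $Y_0=0$. The numbers $t_j=\dim T_j$ add up to $\dim V^n-\dim\Omega=\dim K$.

Choose a retraction $\rho_j:\Omega\to T_j$. Let $x_j=\rho_jX_j$, with additional side information $X_j\bmod T_j$. Let $y_j=\rho_jY_{j-1}$, with additional side information $Y_{j-1}\bmod T_j$. These are independent noises on $T_j$, and $x_j$ has maximal slope at most $h$. Let $\Gamma_j$ be the quantity attached to them in Lemma~\ref{asym}.

We estimate $\phi(K)$ in two ways. First,
\[
\phi(K)=\sum_jH(X_j)-H(Y_J)=\sum_jH(X_j\mid Y_j).
\]
The groups $V_j/T_j$ and $\Omega_{j-1}/T_j$ are in direct sum, so $Y_j$ determines both $X_j\bmod T_j$ and $Y_{j-1}\bmod T_j$. Hence
\[
H(X_j\mid Y_j)=H(x_j)+H(y_j)-H(x_j+y_j)=ht_j-\Gamma_j,
\]
which gives $\sum_j\Gamma_j=\Gamma$.

Second, let $K_j\subset V^n$ be the preimage of $T_j$. By \eqref{chain}, and by conditioning on $X_j,\dots,X_J$,
\[
\phi(K_j)-\phi(K)=H(Y_J\mid Y_J\bmod T_j)\geq H(Y_{j-1}\mid Y_{j-1}\bmod T_j)=H(y_j).
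\]
Also $\phi(K_j)\leq h(\dim K+t_j)$. Together with Lemma~\ref{asym} this yields
\[
\Gamma\geq H(y_j)-ht_j\geq\Bigl(1-h-\frac\kappa{Lh}\Bigr)t_j-\Bigl(2^L+\frac1h\Bigr)\Gamma_j.
\]
Summing over $j$ we obtain
\[
\Bigl(J+2^L+\frac1h\Bigr)\Gamma\geq\Bigl(1-h-\frac\kappa{Lh}\Bigr)\dim K.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{products}]
Fix $L\geq2\kappa/\epsilon^3$. For $h\in[\epsilon,1-\epsilon]$ and a factor $A$ of rate $\rho<1$, Proposition~\ref{onefactor} gives
\[
1-\eta(A\tens V)\geq(1-h)\Bigl(1+\frac{1-\epsilon/2}{(1-\rho)^{-1}+1+2^L+1/\epsilon}\Bigr).
\]
As $\rho\to1$, the last bracket is $1+(1-\epsilon/2)(1-\rho)+O((1-\rho)^2)$. So we can choose $r$ such that it is at least $\rho^{-(1-\epsilon)}$ when $\rho\geq1-r$. A factor of rate $1$ does not increase the maximal slope, by Lemma~\ref{devissage}.

Put $c=R+\epsilon$, and let $R_i$ be the rate of $A_1\tens\cdots\tens A_i$. We apply the above to $A_i$, with alphabet $V=A_1\tens\cdots\tens A_{i-1}\tens E$. The noise on this alphabet is obtained from the ambient noise by a retraction onto $V$, with its class modulo $V$ added to the side information. This does not change the equivocation of any subgroup of $V$ or of its powers. By induction on $i$,
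\[
\eta(A_1\tens\cdots\tens A_i\tens E)\leq\max\bigl(\epsilon,\ 1-c\,R_i^{-(1-\epsilon)}\bigr),
\]
where the right side stays in $[\epsilon,1-\epsilon]$ because $c\geq\epsilon$. Finally $R^{1-\epsilon}\leq(1-\epsilon)R+\epsilon\leq c$, so for $i=m$ the bound is $\epsilon$.
\end{proof}

\begin{remark}
Neither hypothesis on the factors can be omitted. A single semistable factor of rate $1/2$ may be a sum of repetition codes. And let $A$ be the sum of a $[2,1,2]$-code and $\F^{m-2}$, which has rate $1-1/m$ but is unstable. Then $A^{\tens m}$ leaves a fraction about $e^{-2}$ of its positions uncoded.
\end{remark}

\mysubsection{Discussion}

We have measured performance by equivocation. A standard argument converts this into a statement on decoding errors.

\begin{proposition}
Fix a symmetric channel of capacity $c>0$, and a sequence of codes whose rates have upper limit less than $c$. Suppose that they come from a semistable filtered code as in Theorem~\ref{polygon}, or that they are products of semistable codes whose rates tend uniformly to $1$. Then the average symbol error probability under maximum a posteriori decoding tends to $0$.
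\end{proposition}
\begin{proof}
Let $Y'$ be obtained from the output $Y$ by erasing each position with probability $\theta>0$. This is a symmetric channel of capacity $(1-\theta)c$. So for $\theta$ small we have $H(X\mid Y')=o(N)$. Write $Y_{\sim i}$ for the outputs other than $Y_i$. The outputs are independent given $X$, so the chain rule gives
\[
H(X\mid Y')\geq I(X;Y\mid Y')\geq\theta\sum_iI(X_i;Y_i\mid Y_{\sim i}).
\]

The output laws $P_x$, for $x\in\F$, are distinct, since otherwise some line over $\F_p$ would have slope $1$. Relative entropy dominates squared Hellinger distance. So an input law $\pi$ carries information at least
\[
\frac1{2\ln q}\sum_{x,x'}\pi_x\pi_{x'}\bigl\|\sqrt{P_x}-\sqrt{P_{x'}}\bigr\|_2^2\geq\gamma\,(1-\max_x\pi_x),
\]
with $\gamma>0$ depending only on the channel. Apply this to the law of $X_i$ given $Y_{\sim i}$, and sum over $i$.
\end{proof}

Semistability alone does not imply a vanishing block error. Indeed, take the direct sum of the Reed-Muller flag, normalized to mean $0$, and one coordinate of weight $0$. It is semistable, yet for $\lambda\geq0$ the code $C_m(\lambda)$ has a word of weight $1$. We leave open whether the block error vanishes for every stable filtered code of length at least $2$, as it does for Reed-Muller codes by \cite{AS}.

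\end{document}
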